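# Condensate fluctuations of the trapped dilute Bose gas in the canonical and microcanonical ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ bosons in a three-dimensional harmonic trap, in the Gross–Pitaevskii limit, at any fixed fraction of the critical temperature. The interaction is repulsive and may have a hard core. We prove that the number of condensed particles has Gaussian fluctuations. The limit law has Politzer's variance in the canonical ensemble and the smaller variance of Navez et al. in the microcanonical one, for energy windows as narrow as one trap quantum. We also compute the partition function and the number of many-body energy levels with relative error $o(1)$, and we approximate the Gibbs state in trace norm by a classical field of fixed mass.

**Contents.** 1. Introduction. 2. Main results. 3. The classical field with fixed mass. 4. Free energy upper bound. 5. Free energy lower bound. 6. From the free energy to limit laws. 7. From the canonical to the microcanonical ensemble. Appendix A. Bounds on collisions.

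## 1. Introduction

Below the critical temperature, a finite fraction of the atoms in a trapped Bose gas occupies a single orbital. To leading order, the mean of this occupation number $\mathcal N_0$ is the same in all statistical ensembles, but its fluctuations are not. Their determination is an old problem, reviewed in [Kr]. For a dilute gas in a trap the standard Hamiltonian is
$$
H_N=\sum_{i=1}^N\tfrac12\left(-\Delta_{x_i}+|x_i|^2\right)+\sum_{i<j}N^2V\big(N(x_i-x_j)\big),\qquad x_i\in\mathbb R^3,
$$
and condensation sets in at $T_c=(N/\zeta(3))^{1/3}$. Three groups of results bear on the question.

**The ideal gas.** For $V=0$, Politzer [Po] found the canonical variance $\zeta(2)T^3$. Chatterjee and Diaconis [CD] proved the corresponding central limit theorem, and Deuchert and Li [DL] studied large deviations. For an isolated gas, Navez, Bitouk, Gajda, Idziaszek and Rzążewski [Na] obtained the smaller value
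$$
\Big(\zeta(2)-\frac{3\zeta(3)^2}{4\zeta(4)}\Big)T^3. \tag{1.1}
$$
A reduction with respect to the canonical value has been observed experimentally [Ch]. The effect of interactions has been debated on the basis of approximate theories [GPS, Id, Kr].

**The dilute gas.** Deuchert, Seiringer and Yngvason [DSY] proved condensation for $H_N$ at $T\propto T_c$ and computed the free energy up to $o(N)$. For the homogeneous gas see [DS], and [BDS] for a second-order upper bound. An error $o(N)$ does not resolve fluctuations of order $\sqrt N$.

**The mean-field gas.** For regular interactions, Gibbs states have been related to classical fields in [LNR1, LNR2, FKSS, Li], and at fixed particle number in one dimension by Dinh and Rougerie [DR]. For the grand-canonical mean-field gas on the torus at $T\propto T_c$, trace-norm approximations and counting statistics are obtained in [DNN, DNR].

We prove here that the laws of Politzer and of Navez et al. hold for $H_N$ with a general repulsive $V$ of finite range, hard spheres included. To our knowledge no limit law for $\mathcal N_0$ was known for the dilute gas at $T\propto T_c$, in either ensemble. There are three difficulties.

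- The free energy, of order $N^{4/3}$, is needed up to $o(N^{1/3})$, with a singular interaction.
- The microcanonical ensemble lives on a set of canonical probability $O(N^{-1/2})$. A trace-norm approximation of the Gibbs state is therefore insufficient, and we need a local limit theorem for the energy.
- The operators $\mathcal N_0$ and $H_N$ do not commute.

## 2. Main results

**Assumption 2.1 (The interaction potential).** *The function $V:\mathbb R^3\to[0,\infty]$ is measurable and radial, and it vanishes for $|x|>R$.*

The scattering length $\mathfrak a$ is defined by $4\pi\mathfrak a=\min\int|\nabla f|^2+Vf^2$, over functions $f$ tending to $1$ at infinity. The minimizer $f$ is radial and non-decreasing, $0\le f\le1$, and $f=1-\mathfrak a/|x|$ for $|x|\ge R$ [LSSY, Appendix C]. We set
$$
h=\tfrac12(p^2+|x|^2),\quad p=-i\nabla,\quad V_N=N^2V(N\cdot),\quad g=4\pi\mathfrak a/N.
$$

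### 2.1. Quantum and classical models

On $\mathfrak h^n=L^2_{\rm sym}(\mathbb R^{3n})$ let $H_n=\sum_ih_i+\sum_{i<j}V_N(x_i-x_j)$, defined as a quadratic form. If there is a hard core, $H_n=+\infty$ on the orthogonal complement of the form domain. With $\beta=1/T$, put
$$
Z_n=\operatorname{Tr}e^{-\beta H_n},\qquad \Gamma_n=Z_n^{-1}e^{-\beta H_n}.
$$
We always consider temperatures with $T/T_c\to t\in(0,1)$, so that $N\asymp T^3$.

For $\lambda\ge0$ let $\varphi_\lambda>0$ be the normalized minimizer of $\langle\varphi,h\varphi\rangle+\frac\lambda2\int|\varphi|^4$. It is a radial Schwartz function, locally uniformly in $\lambda$. It is the ground state of $h+\lambda\varphi_\lambda^2$, and the eigenvalue $\mu(\lambda)$ is continuous and non-decreasing. For large $N$ we may thus define $M>0$ by
$$
M+\zeta(3)T^3+\zeta(2)\,\mu(gM)\,T^2=N. \tag{2.1}
$$
We abbreviate
$$
\varphi=\varphi_{gM},\quad \mu=\mu(gM),\quad \rho_0=M\varphi^2,\quad U=g\rho_0,\quad D=h+U-\mu .
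$$
The condensate number is $\mathcal N_0=a^*(\varphi)a(\varphi)$.

Let $(u_j)_{j\ge1}$ be a real orthonormal eigenbasis of $D$ on $\varphi^\perp$, with eigenvalues $\varepsilon_j$ and definite angular momenta $l_j$. On $\varphi^\perp$ define
$$
\gamma=(e^{\beta D}-1)^{-1},\qquad \mathcal K=2D^{-1/2}UD^{-1/2}.
$$
We write $\gamma_j$ for the eigenvalues of $\gamma$ and $\rho_\gamma(x)=\gamma(x,x)$. The operator $\mathcal K$ is Hilbert–Schmidt, so $\det_2(1+\mathcal K)=\det((1+\mathcal K)e^{-\mathcal K})$ is defined.

**Definition 2.2 (The fixed-mass Gibbs measure).** *Let $z_j,z_j'$ be independent standard real Gaussians, and let $m$ be an independent variable with density $m^ne^{-m}/n!$ on $(0,\infty)$. Set*
$$
\xi=\sum_j\sqrt{\gamma_j/2}\,(z_j+iz_j')u_j,\qquad u=\frac{\sqrt{m-\|\xi\|_2^2}\,\varphi+\xi}{\sqrt m},\qquad \rho=n|u|^2 .
$$
*Expectations involving $u$ are restricted to the event $m>\|\xi\|_2^2$. The measure $\mathfrak m_n$ on the unit sphere of $L^2(\mathbb R^3)$ is the law of $u$, weighted by $\exp(-\frac{\beta g}2\|\rho-\rho_0\|_2^2)$ and normalized.*

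### 2.2. Limit theorems

Set $e=\int(U\rho_\gamma+g\rho_\gamma^2)$ and
$$
\mathsf F_n=\mu n-\tfrac12\int U\rho_0+T\sum_j\log(1-e^{-\beta\varepsilon_j})+e+\tfrac T2\log{\det}_2(1+\mathcal K).
$$

**Theorem 2.3 (The canonical ensemble).** *Let $N\to\infty$ with $T/T_c\to t\in(0,1)$. Then*
$$
-T\log Z_N=\mathsf F_N+o(T),\qquad \Big\|\Gamma_N-\int|u^{\otimes N}\rangle\langle u^{\otimes N}|\,d\mathfrak m_N(u)\Big\|_1\to0. \tag{2.2}
$$
*In the state $\Gamma_N$, the law of $T^{-3/2}(\mathcal N_0-M)$ converges to the centered Gaussian of variance $\zeta(2)$.*

**Theorem 2.4 (The microcanonical ensemble).** *Let $E=E_N$ satisfy $E/(3\zeta(4)T_c^4)\to t^4$ with $t\in(0,1)$, and define $T$ by $\operatorname{Tr}H_N\Gamma_N=E$. Let $\Delta=\Delta_N\in\{1,2,\dots\}\cup\{\infty\}$ be arbitrary, and put $\Pi_N=\mathbf 1(E-\Delta<H_N\le E)$. Then $T/T_c\to t$ and*
$$
\operatorname{Tr}\Pi_N=(1+o(1))\,(1-e^{-\beta\Delta})\,\frac{e^{\beta(E-\mathsf F_N)}}{\sqrt{24\pi\zeta(4)T^3}}. \tag{2.3}
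$$
*In the state $\Pi_N/\operatorname{Tr}\Pi_N$, the law of $T^{-3/2}(\mathcal N_0-M)$ converges to the centered Gaussian of variance*
$$
\zeta(2)-\frac{3\zeta(3)^2}{4\zeta(4)}\approx0.391\,\zeta(2).
$$

Thus the interaction does not change the limit laws. It does change the condensate orbital, and through (2.1) it shifts the center $M$ by an amount of order $N^{2/3}$, which exceeds the fluctuations. No averaging over $E$ is involved. The width $\Delta=1$ is optimal, since for $V=0$ the spectrum is $3N/2+\mathbb N$.

### 2.3. Proof strategy

The Gibbs state minimizes $\mathcal F[\Gamma]=\operatorname{Tr}H_n\Gamma+T\operatorname{Tr}\Gamma\log\Gamma$. In terms of the relative entropy $\mathcal H(\Gamma,\Gamma')=\operatorname{Tr}\Gamma(\log\Gamma-\log\Gamma')$,
$$
\beta\mathcal F[\Gamma]+\log Z_n=\mathcal H(\Gamma,\Gamma_n)\ge\tfrac12\|\Gamma-\Gamma_n\|_1^2. \tag{2.4}
$$
We shall also use a consequence of the Golden–Thompson inequality:
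$$
\operatorname{Tr}\Gamma B\le\mathcal H(\Gamma,\Gamma')+\log\operatorname{Tr}\Gamma'e^B. \tag{2.5}
$$

We compare $\Gamma_n$ with a classical measure through matching free energy bounds. This is the scheme of [LNR1], carried out for measures of fixed mass in [DR]. As in [Li], the trial state is built on an exact coherent-state representation of the free state. We multiply it by a Jastrow factor, following [Dy]. For the lower bound we complete a square, as in [BFS, NNRT], which replaces $V_N$ by a soft potential.

The microcanonical ensemble is reached in three steps. **First**, Theorem 2.3 at nearby temperatures gives a joint central limit theorem for $H_N$ and $\mathcal N_0$. **Second**, particles of large angular momentum almost never collide. Adding one of them shifts the energy by a known amount, and this forces the law of $\beta H_N$ to be locally flat. (For classical random variables, the passage from a smoothness bound to a local limit theorem is developed in [RR].) **Third**, the center of mass is an exact harmonic oscillator [Ko], which lets us reduce the window from $T$ to $1$.

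### 2.4. Possible extensions

**Moments.** We prove convergence in law. Convergence of the variance of $\mathcal N_0$ would need further tail bounds.

**Other regimes.** Section 7 uses the isotropy of the trap. We do not treat the critical window, nor the Thomas–Fermi regime $\mathfrak a\to\infty$, in which anomalous fluctuations are predicted [GPS].

## 3. The classical field with fixed mass

In Sections 3–5 and 6.1 we keep $g,M,\varphi,D$ as defined from $N$ and the given temperature $T_N$. We allow however
$$
n=N+O(\sqrt N),\qquad T=T_N\big(1+O(N^{-1/2})\big), \tag{3.1}
$$
with $\gamma,\xi,e,\mathsf F_n$ computed at $T$. Constants may depend on $R$, $t$ and the bounds in (3.1). The symbol $O(T^{-\infty})$ means smaller than every power of $1/T$.

### 3.1. The free state

We have $\varepsilon_j\ge c>0$, and the $\varepsilon_j$ differ from the eigenvalues of $h$ by $O(1)$. Elliptic regularity gives, for each $l$,
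$$
\|\langle p\rangle^{2l}(1+D)^{-l}\|\le C_l. \tag{3.2}
$$
For $s\le1$ we have $\operatorname{Tr}e^{-sh}=s^{-3}+O(s^{-1})$ and $0\le\operatorname{Tr}(e^{-sh}-e^{-s(h+U)})\lesssim s^{-1/2}$. Hence $\operatorname{Tr}e^{-sD}=s^{-3}+\mu s^{-2}+O(s^{-1})$. Also $e^{-sD}(x,x)\lesssim s^{-3/2}$. We sum over $s\in\beta\mathbb N$, using the spectral gap for $s>1$, and find
$$
\operatorname{Tr}\gamma=\zeta(3)T^3+\zeta(2)\mu T^2+O(T\log T),\qquad\|\rho_\gamma\|_\infty\lesssim T^{3/2}. \tag{3.3}
$$
So $e\lesssim T^{3/2}$ and $n-M-\operatorname{Tr}\gamma=O(T^{3/2})$. The last quantity is $O(T\log T)$ if $n=N$ and $T=T_N$. Riemann sums give
$$
T^{-3}\sum_j(\beta\varepsilon_j)^q\gamma_j(1+\gamma_j)\to\zeta(2),\ 3\zeta(3),\ 12\zeta(4)\quad\text{for }q=0,1,2, \tag{3.4}
$$
and $\sum_j\varepsilon_j\gamma_j\sim3\zeta(4)T^4$.

The lower bound involves a modified operator. With $\Lambda=T^{1.01}$ and a constant $c_0\in(0,1]$ fixed in Section 5, let
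$$
\tilde D=D\,\mathbf 1(D\le\Lambda)+c_0\sqrt{\Lambda D}\,\mathbf 1(D>\Lambda).
$$
A tilde indicates that $\tilde D$ replaces $D$ in the definition of $\gamma$. Since $\operatorname{Tr}(1+D)^l(\tilde\gamma-\gamma)=O(T^{-\infty})$ for all $l$, the two lemmas below hold for both choices, with the same proofs.

Write $d\Gamma(B)=\sum_iB_i$. Let $\Gamma^0=e^{-\beta d\Gamma(D)}/Z^0$ be the free canonical state on $\mathfrak h^n$.

**Lemma 3.1 (Upper symbol of the free canonical state).** *With $c_n=1/\mathbb P(m>\|\xi\|_2^2)\to1$,*
$$
\Gamma^0=c_n\mathbb E\,|u^{\otimes n}\rangle\langle u^{\otimes n}|,\qquad Z^0=c_n^{-1}\prod_j(1-e^{-\beta\varepsilon_j})^{-1}.
$$
*Given $u$, let $\mathcal N_+$ have the law of $n-\mathcal N_0$ in $u^{\otimes n}$. Then $(\xi,\mathcal N_+)$ has the law of $(\xi,\sum_jn_j)$ restricted to $\sum_jn_j\le n$. Here, given $\xi$, the $n_j$ are independent Poisson variables with means $|\langle u_j,\xi\rangle|^2$.*

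*Proof.* The free Gibbs state on the Fock space over $\varphi^\perp$ is the average of the coherent states of $\xi$. The identity on the Fock space over $\mathbb C\varphi$ is the integral of the coherent states of $z\varphi$ against $d^2z/\pi$. Project the tensor product onto $\mathfrak h^n$. The coherent state of $v=z\varphi+\xi$ becomes $e^{-\|v\|^2}|v^{\otimes n}\rangle\langle v^{\otimes n}|/n!$. By phase invariance of $\xi$ we may take $z\ge0$, and the substitution $m=|z|^2+\|\xi\|_2^2$ gives both formulas.

Chebyshev's inequality and $t<1$ give $c_n\to1$. Finally, $\mathcal N_+$ is binomial with parameters $n$ and $\|\xi\|_2^2/m$. Integrating over $m$ turns this into the Poisson law of mean $\|\xi\|_2^2$, restricted to $\{0,\dots,n\}$. ∎

### 3.2. The interaction energy

Fix a radial $\hat\eta\in C_c^\infty$ with $0\le\hat\eta\le1$, equal to $1$ for $|p|\le10$ and to $0$ for $|p|\ge20$. Let
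$$
k=T^{0.51},
$$
and let $\eta_k$ be the convolution kernel of $\hat\eta(p/k)$. For $w=g\delta_0$ or $w=g\eta_k$, write $\|\psi\|_w^2=\langle\psi,w*\psi\rangle\le g\|\psi\|_2^2$.

By the Kato–Seiler–Simon inequality [Si, Theorem 4.1], $\langle p\rangle^{1/20}\varphi D^{-9/20}$ is bounded in the Schatten class $\mathfrak S^4$, uniformly in $N$. In particular $\mathcal K\ge0$ is bounded in $\mathfrak S^2$, and $\|\mathcal K\mathbf 1(D>L)\|_2\to0$ uniformly as $L\to\infty$. The variable
$$
Q=\tfrac12\sum_{i,j}\mathcal K_{ij}(z_iz_j-\delta_{ij})
$$
is thus bounded in $L^2$, and $\mathbb Ee^{-sQ}=\det_2(1+s\mathcal K)^{-1/2}$ is bounded for each $s>0$.

**Lemma 3.2 (Typical fields).** *For either choice of $w$ there is an event $\mathcal A$, with $\mathbb P(\mathcal A^c)\lesssim e^{-cT^{0.6}}$, on which*
$$
\|\rho\|_\infty\lesssim N,\qquad\|\rho-\rho_0\|_2^2\lesssim NT^{1.6},\qquad\tfrac\beta2\|\rho-\rho_0\|_w^2=\beta e+Q+r. \tag{3.5}
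$$
*The remainder satisfies $\mathbb E[e^{s|r|};\mathcal A]\to1$ for every $s>0$. On an event $\mathcal A'\subset\mathcal A$ of probability $1-o(1)$ we also have*
$$
\|\rho-\rho_0\|_\infty\lesssim NT^{-0.7},\qquad\|\nabla\rho\|_2+\|\nabla\rho\|_\infty\lesssim N. \tag{3.6}
$$

*Proof.* **Step 1. The events.** A seminorm of a Gaussian vector exceeds its mean by $x$ with probability at most $e^{-x^2/2v}$, where $v$ is the largest variance of a real linear functional dominated by the seminorm [BLM]. For $\xi$ we have $v\lesssim T$ if the seminorm is controlled by the $H^1$ norm, because $D\gamma\lesssim T$. For the $L^\infty$ norm, $v\lesssim T^{3/2}$.

By (3.2) and (3.3), $\mathbb E\|\xi\|_q^q\lesssim T^{3+3(q-2)/4}$ and $\mathbb E\|\xi\|_{H^l}^2\lesssim T^{l+3}$. The Gagliardo–Nirenberg inequality with $q,l$ large then gives $\mathbb E\|\xi\|_\infty\lesssim T^{0.76}$ and $\mathbb E\|\nabla\xi\|_\infty\lesssim T^{1.27}$.

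Put $X=2\sqrt M\varphi\operatorname{Re}\xi$ and $\mathcal P=2\langle X,|\xi|^2\rangle_w+\||\xi|^2\|_w^2$. The $L^2$-gradient of $\mathcal P$ with respect to $\xi$ has norm at most $Cg(\sqrt N+\|\xi\|_2)\|\xi\|_\infty^2$. We use the Gaussian Poincaré inequality $\|G-\mathbb EG\|_{L^q}\le C\sqrt q\,\|\nabla G\|_{L^q}$, valid for functions of standard Gaussians [Pi]. As $\|\gamma\|\lesssim T$, it yields
$$
\|\mathcal P-\mathbb E\mathcal P\|_{L^q(\mathbb P)}\lesssim q^{3/2}T^{0.52}\le qT^{0.82},\qquad2\le q\le T^{0.6}. \tag{3.7}
$$

Define $\mathcal A$ by the conditions
$$
|m-n|+\big|\|\xi\|_2^2-\operatorname{Tr}\gamma\big|\le T^{1.8},\qquad\|\varphi\xi\|_2\le T^{0.8},\qquad\|\xi\|_4\le CT^{9/8},
$$
$$
\|\xi\|_\infty\le T^{1.08},\qquad|\mathcal P-\mathbb E\mathcal P|\le T^{1.5}.
$$
The bound on $\mathbb P(\mathcal A^c)$ follows from Bernstein's inequality, Gaussian concentration and (3.7). For $\mathcal A'$ we require in addition $\|\xi\|_\infty\le T^{0.8}$ and $\|\nabla\xi\|_\infty\le T^{1.3}$.

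**Step 2. Expansion.** On $\mathcal A$,
$$
\rho-\rho_0=\delta\varphi^2+\theta_1X+\theta_2|\xi|^2,\qquad\delta=O(T^{1.8}),\quad\theta_i=1+O(T^{-1.2}).
$$
This gives (3.6) and the first two bounds in (3.5). Replacing the $\theta_i$ by $1$ changes $\|\rho-\rho_0\|_w^2$ by $O(T^{0.4})$. The terms containing $\delta$ satisfy
$$
\delta^2\|\varphi^2\|_w^2\lesssim T^{0.6},\qquad|\delta\langle\varphi^2,|\xi|^2\rangle_w|\lesssim T^{0.96},\qquad|\delta\langle\varphi^2,X\rangle_w|\lesssim T^{0.8}|\Xi|,
$$
where $\Xi$ is a centered Gaussian of bounded variance. What remains is $\|X\|_w^2+\mathcal P$.

For $w=g\delta_0$, Wick's rule gives $\frac12\mathbb E(\|X\|_w^2+\mathcal P)=e$. For $w=g\eta_k$ this changes by at most $T^C(T/k^2)^l$ for every $l$, by the Sobolev bounds of Step 1. The change is thus $O(T^{-\infty})$.

The centered part of $\frac\beta2\|X\|_w^2$ is $Q$ with $\mathcal K$ replaced by $2\beta gM\gamma^{1/2}\varphi\,\hat\eta(p/k)\varphi\gamma^{1/2}$, where $\hat\eta$ is absent if $w=g\delta_0$. By the $\mathfrak S^4$ bound, this operator differs from $\mathcal K$ by $o(1)$ in $\mathfrak S^2$. The difference of the two centered quadratic forms therefore has all its exponential moments tending to $1$.

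By (3.7), $\mathbb P(\beta|\mathcal P-\mathbb E\mathcal P|>x)\le C\exp(-c\min(xT^{0.18},T^{0.6}))$. Since $\beta|\mathcal P-\mathbb E\mathcal P|\le T^{0.5}$ on $\mathcal A$, its exponential moments on $\mathcal A$ also tend to $1$. Hölder's inequality concludes the proof. ∎

As $\beta e\lesssim T^{1/2}$, the event $\mathcal A^c$ is negligible in the following consequence: for fixed $s>0$,
$$
\mathbb E\exp\Big(-s\big(\tfrac\beta2\|\rho-\rho_0\|_w^2-\beta e\big)\Big)=\mathbb Ee^{-sQ}+o(1). \tag{3.8}
$$

## 4. Free energy upper bound

**Proposition 4.1 (Free energy upper bound).** *There is a state $\Gamma^{\rm tr}$ with $\mathcal F[\Gamma^{\rm tr}]\le\mathsf F_n+o(T)$ and*
$$
\Big\|\Gamma^{\rm tr}-\int|u^{\otimes n}\rangle\langle u^{\otimes n}|\,d\mathfrak m_n(u)\Big\|_1\to0 .
$$

In this section we use Lemma 3.2 with $w=g\delta_0$.

### 4.1. The Jastrow factor

Let $\ell=T^{-0.9}$. Put $f_\ell(x)=f(Nx)/(1-\mathfrak a/N\ell)$ for $|x|\le\ell$, and $f_\ell=1$ elsewhere. The function $b=1-f_\ell^2\ge0$ is supported in $|x|\le\ell$, and
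$$
B:=\|b\|_1\lesssim\frac{\ell^2}N,\quad\|b\|_2^2\lesssim\frac\ell{N^2},\quad\|\nabla b\|_1\lesssim\frac\ell N,\quad\|\nabla b\|_2^2\lesssim\frac1N .
$$
Moreover $\int|\nabla f_\ell|^2+V_Nf_\ell^2=g/(1-\mathfrak a/N\ell)$. Define
$$
J_l=\prod_{i<j\le l}f_\ell(x_i-x_j)\prod_{i\le l}e^{B\rho_0(x_i)/2},\qquad J=J_n .
$$
The one-body factor compensates the depletion caused by the pair factor. We write $\langle\cdot\rangle_u$ for the expectation in $u^{\otimes n}$.

**Lemma 4.2 (Norm and energy).** *Uniformly on $\mathcal A'$, for $\alpha=1,2$,*
$$
\log\langle J^{2\alpha}\rangle_u=\tfrac\alpha2B\|\rho_0\|_2^2+o(1), \tag{4.1}
$$
*and*
$$
\frac{\big\langle\frac12|\nabla J|^2+\big(\sum_{i<j}V_N(x_i-x_j)-d\Gamma(U)\big)J^2\big\rangle_u}{\langle J^2\rangle_u}\le\frac g2\|\rho-\rho_0\|_2^2-\frac12\int U\rho_0+CT^{0.9}. \tag{4.2}
$$

*Proof.* Let $\bar\rho=|u|^2$, which is uniformly bounded, and let $b_\alpha=1-f_\ell^{2\alpha}$. For $l\le n$ let $y_l=\int J_l^{2\alpha}\bar\rho^{\otimes l}$, and let $\mathsf E_l$ be the expectation for the probability density $J_l^{2\alpha}\bar\rho^{\otimes l}/y_l$. Its $q$-point marginal is
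$$
\bar\rho_l^{(q)}(x_1,\dots,x_q)=\frac{y_{l-q}}{y_l}J_q^{2\alpha}\,\bar\rho^{\otimes q}\;\mathsf E_{l-q}\Big[\prod_{i\le q}\prod_{j\le l-q}\big(1-b_\alpha(x_i-x_j')\big)\Big], \tag{4.3}
$$
the expectation being over the $x'_j$.

The product lies between $1-\sum b_\alpha$ and $1$. Integrating (4.3) with $q=1$ thus gives $y_l/y_{l-1}=1+O(\ell^2)$. It follows that $\bar\rho_l^{(q)}\lesssim\bar\rho^{\otimes q}$ for $q\le3$, and then that $\bar\rho_l^{(1)}=\bar\rho\,(1+O(\ell^2))$. By the second Bonferroni inequality and $N\|b\|_2^2\lesssim\ell^4$, the expectation in (4.3) equals
$$
1-(l-q)\sum_{i\le q}(b_\alpha*\bar\rho)(x_i)+O(\ell^4). \tag{4.4}
$$

Integrating again with $q=1$ and summing $\log(y_l/y_{l-1})$ over $l$, we get
$$
\log y_n=\alpha B\int\rho\rho_0-\tfrac12\int\rho\,(b_\alpha*\rho)+O(N\ell^4).
$$
Replacing $b_\alpha$ by $\alpha b$ costs $O(N^2\|b\|_2^2)=O(\ell)$. Replacing $b$ by $B\delta_0$ costs $O(B\ell^2\|\nabla\rho\|_2^2)=O(N\ell^4)$. Since $N\ell^4\lesssim T^{-0.6}$ and $B\|\rho-\rho_0\|_2^2\lesssim T^{-0.2}$, we obtain (4.1).

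Now take $\alpha=1$ and $l=n$. By (3.6), $(n-q)b*\bar\rho=B\rho_0+O(T^{-2.5})$. So (4.4) cancels the one-body factors in (4.3). The constant in (4.3) is fixed by normalization, and for $q\le3$
$$
\bar\rho_n^{(q)}=\big(1+O(T^{-2.5})\big)\,\bar\rho^{\otimes q}\prod_{i<j\le q}f_\ell^2(x_i-x_j).
$$
We insert this in the left side of (4.2) and expand $|\nabla J|^2$.

- The pair terms give at most $\frac g2\|\rho\|_2^2+C\ell^{-1}$, by Young's inequality.
- The term with $U$ gives $-\int U\rho+O(T^{0.5})$.
- The terms containing $\nabla\rho_0$ are $O(N\ell^3)=O(T^{0.3})$.
- The three-body term has integrand $\nabla b(x_1-x_2)\cdot\nabla b(x_1-x_3)\,(1-b(x_2-x_3))$. It is bounded by a constant times
$$
N\|b*\nabla\rho\|_\infty^2+N^3\|\nabla b\|_1\|\nabla b\|_2\|b\|_2+T^{-2.5}N\ell^2\lesssim T^{0.15}.
$$

Adding these contributions gives (4.2). ∎

### 4.2. The trial state and its entropy

*Proof of Proposition 4.1.* Let
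$$
\mathcal G=z^{-1}\mathbf 1_{\mathcal A'}e^{-Q-r},\qquad z=\mathbb E[e^{-Q-r};\mathcal A']={\det}_2(1+\mathcal K)^{-1/2}+o(1),
$$
and put $\Gamma^1=\mathbb E[\mathcal G\,|u^{\otimes n}\rangle\langle u^{\otimes n}|]$. By Lemma 3.2, $\mathbb E\mathcal G^2$ and $\mathbb E[\mathcal G|Q+r|]$ are bounded. By (3.8), $\Gamma^1$ is within $o(1)$ in trace norm of the mixture defined by $\mathfrak m_n$.

Let $F$ be the positive multiple of $J$ such that $\operatorname{Tr}F^2\Gamma^1=1$, and set
$$
\Gamma^{\rm tr}=F\Gamma^1F.
$$
By (4.1), $\langle F^2\rangle_u\to1$ uniformly on $\mathcal A'$ and $\operatorname{Tr}(F^2-1)^2\Gamma^1\to0$. Hence $\|\Gamma^{\rm tr}-\Gamma^1\|_1\to0$ and $\operatorname{Tr}\Gamma^1F^2\log F^2\le o(1)$.

The Araki–Lieb–Thirring inequality [Ar] states that $\operatorname{Tr}(F\Gamma^1F)^s\le\operatorname{Tr}F^{2s}(\Gamma^1)^s$ for $s\ge1$, with equality at $s=1$. Differentiating there gives
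$$
\operatorname{Tr}\Gamma^{\rm tr}\log\Gamma^{\rm tr}\le\operatorname{Tr}F^2\Gamma^1\log\Gamma^1+\operatorname{Tr}\Gamma^1F^2\log F^2 .
$$
For the energy, write $H_n=\mu n+d\Gamma(D)+\sum V_N-d\Gamma(U)$ and use
$$
\langle F\Psi,d\Gamma(D)F\Psi\rangle=\operatorname{Re}\langle F^2\Psi,d\Gamma(D)\Psi\rangle+\tfrac12\int|\nabla F|^2|\Psi|^2 .
$$
With $\mathcal L=\log\Gamma^1-\log\Gamma^0$, (4.2) and (3.5) now give
$$
\beta\mathcal F[\Gamma^{\rm tr}]\le\beta\Big(\mu n-\tfrac12\int U\rho_0+e\Big)-\log Z^0+\operatorname{Re}\operatorname{Tr}F^2\Gamma^1\mathcal L+\mathbb E[\mathcal G(Q+r)]+o(1). \tag{4.5}
$$

Expand in eigenbases of $\Gamma^1$ and $\Gamma^0$ and use $\log^2x\le x+x^{-1}$. This shows that
$$
\|(\Gamma^1)^{1/2}\mathcal L\|_2^2\le1+\operatorname{Tr}\Gamma^1(\Gamma^0)^{-1}\Gamma^1\le1+\mathbb E\mathcal G^2 .
$$
The last step is the operator Cauchy–Schwarz inequality applied to the mixtures $\Gamma^1$ and $\Gamma^0$. We may therefore replace $F^2$ by $1$ in (4.5), with an error $o(1)$. By monotonicity of the relative entropy,
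$$
\operatorname{Tr}\Gamma^1\mathcal L\le\mathbb E[\mathcal G\log\mathcal G]=-\log z-\mathbb E[\mathcal G(Q+r)].
$$
Together with the formula for $Z^0$, this proves the proposition. ∎

## 5. Free energy lower bound

**Proposition 5.1 (Free energy lower bound and coercivity).** *We have $-T\log Z_n\ge\mathsf F_n-o(T)$. Moreover, every state $\Gamma$ on $\mathfrak h^n$ satisfies*
$$
\mathcal H(\Gamma,\tilde\Gamma^0)\le2\mathcal H(\Gamma,\Gamma_n)+C. \tag{5.1}
$$

In this section $w=g\eta_k$ and $W=\sum_{i<j}w(x_i-x_j)$. Let $\kappa_k(x)=k^3\langle kx\rangle^{-4}$ and
$$
\varrho(x)=\sum_i\kappa_k(x-x_i).
$$
Let $\theta$ be a fixed smooth function of $\|\varrho\|_2/(NT^{0.1})$, equal to $0$ on $[0,1]$ and to $\pi/2$ on $[2,\infty)$. We put $\chi=\cos\theta$. This cutoff removes configurations of abnormally high density.

### 5.1. Reduction to a soft potential

**Lemma 5.2 (Operator inequality).** *If $c_0$ is small enough, then*
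$$
H_n\ge\mu n+d\Gamma(\tilde D)+\chi^2W-d\Gamma(U)-CT^{0.72}.
$$

*Proof.* The scattering length of $\min(V,A)$ increases to $\mathfrak a$ as $A\to\infty$. We may thus lower $V$ to a bounded potential, changing $\mathfrak a$ by at most $N^{-3}$. No constant below depends on $\|V\|_\infty$.

Let $v=V_Nf(N\cdot)$ and $\omega=1-f(N\cdot)=(-\Delta)^{-1}v$. Split $v=v_<+v_>$ with $v_<=v*\eta_k$. Since $v$ is radial and supported in $|x|\le R/N$, we have $n^2\|v_<-w\|_\infty\lesssim k^5/N\to0$. Also $|v_<|\lesssim N^{-1}\kappa_k$ and $\|v_>\|_1\lesssim N^{-1}$.

Choose a smooth radial $\tau(p)=k^2\tau_1(p/k)$, equal to $p^2/2$ for $|p|\le k/2$ and to $k|p|/4$ for $|p|\ge k$, with $c\min(p^2,k|p|)\le\tau\le p^2/2$. With $\Theta=\mathbf 1(|p|>k)$, write
$$
\tfrac12p^2=\tau(p)+\tfrac18k^2\Theta+\mathfrak t(p),\qquad\mathfrak t\ge0 .
$$
Let $G=(1-\hat\eta(5p/k))/\mathfrak t(p)$. Its convolution kernel has $L^1$ norm $O(k^{-2})$. For $|p|\ge8k$ we have $G=1/\mathfrak t\le2p^{-2}+Ck|p|^{-3}$.

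**Step 1. Completing the squares.** Let $L=\hat\eta(10p/k)$ and $\Pi=\Pi_{ij}=L_iL_j$. Two-body functions act in the variable $x_i-x_j$. By momentum conservation, $\Pi v_>\Pi=0$, and both particles have momenta at least $8k$ on the range of $v_>\Pi$. Expanding $(1-(1-\omega)\Pi)^*V_N(1-(1-\omega)\Pi)\ge0$ gives
$$
V_N\ge v_<-(1-\Pi)v_<(1-\Pi)+\Pi v\omega\Pi+v_>\Pi+\Pi v_> . \tag{5.2}
$$
The last two terms, summed over pairs, equal $\sum_i(B_i+B_i^*)$, where $B_i=\frac12\sum_{j\ne i}(v_>\Pi)_{ij}$. Moreover
$$
\mathfrak t(p_i)+B_i+B_i^*\ge-B_i^*G_iB_i. \tag{5.3}
$$

**Step 2. Error terms.** Let $\Psi$ be supported where $\|\varrho\|_2\le2NT^{0.1}$. As $\kappa_k\lesssim\kappa_k*\kappa_k$, on this set
$$
\|\varrho\|_\infty\lesssim k^{3/2}\|\varrho\|_2\lesssim NY,\qquad Y:=T^{0.865}.
$$
For any operator $A_l$ acting on particle $l$ alone, it follows that
$$
\sup_x\sum_{i\ne l}\kappa_k(x-x_i)\lesssim NY\quad\text{on the support of }A_l\Psi. \tag{5.4}
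$$
We also use the pointwise bound $|L\psi|^2\lesssim\kappa_k*|\psi|^2$.

Write $1-\Pi=(1-L_i)+L_i(1-L_j)$. By (5.4), the second term of (5.2), summed over pairs, is bounded in expectation by $CY\sum_l\|\Theta_l\Psi\|^2$.

Next consider the terms of $\sum_iB_i^*G_iB_i$ with three distinct particles. On the range of $(v_>\Pi)_{il}$ particle $l$ has momentum larger than $k$, and likewise for $j$. Hence
$$
\langle(v_>\Pi)_{il}\Psi,G_i(v_>\Pi)_{ij}\Psi\rangle=\langle(v_>\Pi)_{il}\Theta_j\Psi,G_i(v_>\Pi)_{ij}\Theta_l\Psi\rangle .
$$
By the Cauchy–Schwarz inequality in position space, the modulus is bounded by
$$
\tfrac12\int|v_>|(x_i-x_j)\,(|G|*|v_>|)(x_i-x_l)\,|\Pi_{ij}\Theta_l\Psi|^2
$$
plus the same term with $j$ and $l$ exchanged. Bound $L_i,L_j$ by $\kappa_k$ and sum over $i,j$ using (5.4). The total is at most
$$
C(NY)^2\|v_>\|_1^2\|G\|_1\sum_l\|\Theta_l\Psi\|^2\lesssim Y^2k^{-2}\sum_l\|\Theta_l\Psi\|^2 .
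$$
Since $Y+Y^2k^{-2}=o(k^2)$, the two errors found so far are absorbed by $\frac18k^2\sum_l\Theta_l$.

The terms with two particles remain. Regard $\Phi=\Pi_{ij}\Psi$ as a function of $x_i$, the other variables being fixed. For $|p|>22k$ the Fourier transforms of $v_>\Phi$ and $v\Phi$ coincide. The squares of both transforms are bounded everywhere by $CN^{-1}\int(v+|v_<|)|\Phi|^2$. The Cauchy–Schwarz inequality for the positive Coulomb kernel gives $\langle v\Phi,p^{-2}v\Phi\rangle\le\int v\omega|\Phi|^2$.

We use the uniform bound for the shell $8k\le|p|\le22k$, and for the term $Ck|p|^{-3}$ up to $|p|=N$. For $|p|>N$ we use $k|p|^{-3}\le(k/N)p^{-2}$. This yields
$$
\langle v_>\Phi,Gv_>\Phi\rangle\le2\int v\omega|\Phi|^2+C\,\frac{k\log N}N\int(v+|v_<|)|\Phi|^2 .
$$
After applying $\frac14\sum_{i\ne j}$, the first term is cancelled exactly by $\sum_{i<j}\Pi v\omega\Pi$. The second is at most
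$$
C\,\frac{k\log N}{N^2}\int\|\varrho\|_2^2\,|\Psi|^2\lesssim T^{0.72}\|\Psi\|^2 .
$$
We conclude that, on such $\Psi$,
$$
d\Gamma(p^2/2)+\sum V_N\ge d\Gamma(\tau)+W-CT^{0.72}. \tag{5.5}
$$

**Step 3. Localization.** Apply the IMS formula with $\cos\theta$ and $\sin\theta$. On the first piece use (5.5). On the second use $V_N\ge0$ and $p^2/2\ge\tau$. Then undo the localization in $d\Gamma(\tau)$.

Away from the origin, $|x|^2$ times the kernel of $\tau$ has $L^1$ norm bounded uniformly in $k$. Both localization errors are therefore at most $C\sum_i\|\nabla_i\theta\|_\infty^2\lesssim k^5/N\to0$. Thus
$$
H_n\ge d\Gamma(\tau+|x|^2/2)+\chi^2W-CT^{0.72}.
$$

**Step 4. The one-body operator.** Put $D'=\tau+|x|^2/2+U-\mu$. The difference $D-D'$ is a multiplier supported in $|p|\ge k/2$ and bounded by $p^2$. Since $\Lambda/k^2=T^{-0.01}$, (3.2) gives $\|(D-D')\mathbf 1(D\le\Lambda)\|=O(T^{-\infty})$.

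Taking square roots in $D\lesssim(\langle p\rangle+\langle x\rangle)^2$, we get for $1\le s\le k$
$$
D'\ge cs(|p|+|x|)-Cs^2\ge c's\sqrt D-C's^2 .
$$
Choose $s$ to be a small multiple of $\sqrt\Lambda$. The compression of $D'$ to $\{D>\Lambda\}$ is then at least $c_0\sqrt{\Lambda D}$. Hence $D'\ge\tilde D-O(T^{-\infty})$, and the lemma follows. ∎

### 5.2. Exponential integrability

Define the multiplication operator $\mathcal V=\beta\big(\chi^2W-d\Gamma(U)+\frac12\int U\rho_0-e\big)$.

**Lemma 5.3 (The soft potential in the free state).** *For $s=1,2$,*
$$
\operatorname{Tr}\tilde\Gamma^0e^{-s\mathcal V}\le\mathbb Ee^{-sQ}+o(1).
$$

*Proof.* We apply Lemma 3.1 to $\tilde\Gamma^0$. Given $u$, the positions are independent with density $\bar\rho=\rho/n$. Put $\vartheta=\sum_i\delta_{x_i}-\rho$, and write $\mathsf E$ for the conditional expectation.

**Step 1. Removing the cutoff.** We have $\|\rho\|_2\lesssim N+\|\xi\|_4^2$ if $m\ge n/2$. By Gaussian concentration, for any small $c_1>0$, we have $\|\rho\|_2\le c_1NT^{0.1}$ except with probability $e^{-cT^{2.1}}$.

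The function $\kappa_k*\vartheta$ is a sum of independent centered vectors in $L^2$, each of norm at most $A=Ck^{3/2}$. Its weak variance is at most $v=Ck^{3/2}\|\rho\|_2$, and its mean norm is $O(\sqrt Nk^{3/2})$. Talagrand's inequality [BLM, Chapter 12] says that the norm of such a sum exceeds twice its mean by $x$ with probability at most $\exp(-c\min(x^2/v,x/A))$. Taking $x=NT^{0.1}/2$, we obtain $\mathbb P(\chi<1)\lesssim e^{-cT^{2.1}}$.

On the other hand, $W\ge-nw(0)/2$ implies $\mathcal V\ge-CT^2$. We may therefore replace $\mathcal V$ by $\mathcal V_0$, defined in the same way with $\chi=1$.

**Step 2. Decomposition.** As $w*\rho_0=U+O(T^{-\infty})$,
$$
\mathcal V_0=\tfrac\beta2\|\rho-\rho_0+\vartheta\|_w^2-\tfrac\beta2nw(0)-\beta e+o(1)\ge-CT^{0.53}.
$$
So the event $\mathcal A^c$ is negligible. On $\mathcal A$ we have $\mathsf E\|\vartheta\|_w^2=nw(0)-O(1)$, whence
$$
\mathcal V_0=\big(\tfrac\beta2\|\rho-\rho_0\|_w^2-\beta e\big)+\beta\langle\rho-\rho_0,\vartheta\rangle_w+\tfrac\beta2\big(\|\vartheta\|_w^2-\mathsf E\|\vartheta\|_w^2\big)+o(1).
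$$
By (3.8) and the Cauchy–Schwarz inequality, it suffices to show the following. For fixed $s>0$, each of the last two random terms $\mathcal R$ satisfies $\mathsf Ee^{-s\mathcal R}\le1+o(1)$, uniformly on $\mathcal A$.

For the linear term, the function $\beta w*(\rho-\rho_0)$ is $O(\beta)$ in $L^\infty$. By independence and (3.5),
$$
\log\mathsf Ee^{-s\mathcal R}\lesssim\beta^2\int\rho\,|w*(\rho-\rho_0)|^2\lesssim T^{-0.4}.
$$

**Step 3. The quadratic term.** Let $\psi$ be a real Gaussian field with covariance $s\beta w$. Using $\cos x\le1-x^2/2+x^4/24$ for the squared modulus, we find
$$
\mathsf Ee^{-s\beta\|\vartheta\|_w^2/2}\le\mathbb E_\psi\Big|\int\bar\rho\,e^{i\psi}\Big|^n,\qquad\Big|\int\bar\rho\,e^{i\psi}\Big|^n\le\exp\Big(-\frac n2\operatorname{Var}_{\bar\rho}\psi+\frac n2\int\bar\rho\,\psi^4\Big).
$$
Since $\beta w(0)\lesssim T^{-2.47}$, Gaussian concentration gives $\int\bar\rho\,\psi^4\le T^{-3.2}$ except with probability $e^{-cT^{0.87}}$. On the exceptional set we bound the modulus by $1$. This contribution is negligible even after multiplication by $\exp(s\beta\mathsf E\|\vartheta\|_w^2/2)\le e^{CT^{0.53}}$.

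Let $\mathsf C$ be the covariance operator of $\vartheta$ for the scalar product $\langle\cdot,\cdot\rangle_w$. Then
$$
\mathbb E_\psi e^{-\frac n2\operatorname{Var}_{\bar\rho}\psi}=\det(1+s\beta\mathsf C)^{-1/2}\le\exp\Big(-\frac{s\beta}2\operatorname{Tr}\mathsf C+\frac{s^2\beta^2}4\operatorname{Tr}\mathsf C^2\Big).
$$
Here $\operatorname{Tr}\mathsf C=\mathsf E\|\vartheta\|_w^2$ and $\operatorname{Tr}\mathsf C^2\le\iint\rho(x)\rho(y)w(x-y)^2\lesssim k^3$. As $\beta^2k^3\to0$, the proof is complete. ∎

*Proof of Proposition 5.1.* Lemmas 3.1 and 5.2 give, for every state $\Gamma$,
$$
\beta\mathcal F[\Gamma]\ge\beta\mathsf F_n+\log\mathbb Ee^{-Q}+\mathcal H(\Gamma,\tilde\Gamma^0)+\operatorname{Tr}\Gamma\mathcal V-o(1).
$$
Using (2.5) with $B=-\mathcal V$ and Lemma 5.3 gives the lower bound. With $B=-2\mathcal V$ we get instead $\beta\mathcal F[\Gamma]\ge\beta\mathsf F_n+\frac12\mathcal H(\Gamma,\tilde\Gamma^0)-C$. By (2.4) and Proposition 4.1, this implies (5.1). ∎

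## 6. From the free energy to limit laws

### 6.1. Proof of Theorem 2.3

Propositions 4.1 and 5.1, together with (2.4), prove (2.2). They do so for all $(n,T)$ as in (3.1). In particular, at fixed $T$,
$$
Z_n=(1+o(1))\,e^{-\beta\mu(n-N)}Z_N\qquad\text{for }n=N+O(T). \tag{6.1}
$$

The law of $\mathcal N_0$ may now be computed in $\Gamma^1$. The weight $\mathcal G$ is within $o(1)$ of $e^{-Q}/\mathbb Ee^{-Q}$ in $L^1$. By the uniform tail bound on $\mathcal K$, the latter is approximated in $L^1$, uniformly in $N$, by bounded functions of finitely many $z_j$.

In the representation of Lemma 3.1, the corresponding finitely many $n_j$ are $O(T)$ in probability. The remaining $n_j$ are independent of the approximate weight, and they are independent geometric variables with means $\gamma_j$. Lyapunov's theorem applies, since $\sum_j(\gamma_j+\gamma_j^4)\lesssim T^4\ll T^6$. With (3.4) we find that, in the state $\Gamma_n$,
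$$
T^{-3/2}(\mathcal N_0-n+\operatorname{Tr}\gamma)\ \text{ converges in law to the centered Gaussian of variance }\zeta(2). \tag{6.2}
$$
By (2.1) and (3.3), this completes the proof. ∎

### 6.2. Joint law with the energy

From now on $T=T_N$ and $\sigma^2=12\zeta(4)T^3$. For fixed $s\in\mathbb R$ let $\beta'=\beta(1+s/\sigma)$, which is allowed by (3.1).

The proof of (3.3) also gives $|\beta\partial_\beta\rho_\gamma|\lesssim T^{3/2}$, so $\beta e$ changes by $o(1)$ between $\beta$ and $\beta'$. Expanding $\mathsf F_N$ with (3.4), we get
$$
\log\frac{Z_N(\beta')}{Z_N(\beta)}=-(\beta'-\beta)\bar E+\frac{s^2}2+o(1),\qquad\bar E=\mu N-\tfrac12\int U\rho_0+\sum_j\varepsilon_j\gamma_j. \tag{6.3}
$$
Thus $\beta(H_N-\bar E)/\sigma$ converges to a standard Gaussian, together with its moments. In particular
$$
E:=\operatorname{Tr}H_N\Gamma_N=\bar E+o(T\sigma)\sim3\zeta(4)T^4 .
$$
The mean energy is continuous and increasing in $T$, so this proves the assertion $T/T_c\to t$ of Theorem 2.4. Put
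$$
A=\beta(H_N-E),\qquad A^+=\beta(H_{N+1}-E-\mu).
$$
The same argument shows that $A^+/\sigma$ is asymptotically a standard Gaussian in $\Gamma_{N+1}$.

Let $O=o_*(T^{-3/2}(\mathcal N_0-M))$, where $o_*:\mathbb R\to[0,1]$ is Lipschitz. Define the positive measure
$$
\nu_O(dx)=\operatorname{Tr}\big[O\,\Gamma_N\mathbf 1(A\in dx)\big].
$$
Its Laplace transform at $s/\sigma$ equals $e^{(\beta'-\beta)E}Z_N(\beta')/Z_N(\beta)$ times the expectation of $O$ at inverse temperature $\beta'$. By (3.4), passing to $\beta'$ decreases $\operatorname{Tr}\gamma$ by $(c_*s+o(1))T^{3/2}$, where $c_*=3\zeta(3)/\sqrt{12\zeta(4)}$.

Let $(\mathsf X,\mathsf Y)$ be a centered Gaussian vector with variances $1$ and $\zeta(2)$ and covariance $-c_*$. By (6.2) and (6.3), the Laplace transform tends to
$$
e^{s^2/2}\,\mathbb E\,o_*(\mathsf Y+c_*s)=\mathbb E[e^{-s\mathsf X}o_*(\mathsf Y)].
$$
Therefore, weakly,
$$
\nu_O(\sigma\,dx)\to\mathbb E[o_*(\mathsf Y);\mathsf X\in dx]. \tag{6.4}
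$$
The density of the limit at $x=0$ is
$$
c_O=(2\pi)^{-1/2}\,\mathbb E[o_*(\mathsf Y)\mid\mathsf X=0].
$$
The conditional variance of $\mathsf Y$ is $\zeta(2)-c_*^2$, which is the constant in (1.1).

## 7. From the canonical to the microcanonical ensemble

### 7.1. A reservoir of almost free particles

For a fixed interval $I\subset[2,3]$ of positive length, let
$$
\mathcal R_I=\{j:\beta\varepsilon_j\in I,\ l_j\ge T\},
$$
and let $P_I$ be the projection onto these modes. Comparison with $h$ in each angular momentum sector shows that $|\mathcal R_I|\asymp N$. From here on $n_j=a^*(u_j)a(u_j)$.

Let $\iota:\mathfrak h^{N+1}\to L^2(\mathbb R^3)\otimes\mathfrak h^N$ be the inclusion. On the larger space put $A'=\beta D\otimes1+1\otimes A$, and let $P_I$ act on the first factor. Write $\mathsf Z=\operatorname{Tr}e^{-A}$. By (6.1), $\operatorname{Tr}e^{-A^+}\sim\mathsf Z$.

**Lemma 7.1 (Properties of the reservoir).** *We have*
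$$
\big\|P_I\iota\,e^{-A^+/2}-e^{-A'/2}P_I\iota\big\|_2^2\lesssim T^{-5}\,\mathsf Z. \tag{7.1}
$$
*If $|c_j|\le1$, then $Y_c=\sum_{j\in\mathcal R_I}c_j(n_j-\gamma_j)$ satisfies $\langle Y_c^2\rangle\lesssim N$ in both $\Gamma_N$ and $\Gamma_{N+1}$.*

*Proof.* Let $j\in\mathcal R_I$ and let $q\ge0$ be a fixed integer. Testing the eigenvalue equation against $|x|^{-2q}u_j$ gives
$$
\big(l_j(l_j+1)-q^2\big)\int|x|^{-2q-2}u_j^2\le2(\varepsilon_j+\mu)\int|x|^{-2q}u_j^2 .
$$
Hence $\int|x|^{-2q}u_j^2\lesssim T^{-q}$. It follows that $P_I\mathbf 1(|x|\le T^{1/4})$ and $P_IU$ are $O(T^{-\infty})$ in Hilbert–Schmidt norm.

By Duhamel's formula we may then drop $U$ from $A'$ in (7.1). We may also insert $\mathbf 1(|x_1|>T^{1/4})$ after $P_I$. The resulting estimate is Lemma A.2.

In $\tilde\Gamma^0$ the $n_j$ are independent geometric variables, conditioned on an event of probability at least $1/2$. For $j\in\mathcal R_I$ they have bounded means $\gamma_j$. Since $|Y_c|\lesssim N$, Bernstein's inequality gives $\operatorname{Tr}\tilde\Gamma^0e^{cY_c^2/N}\le C$. Now apply (2.5) and (5.1). ∎

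### 7.2. The local limit theorem

**Proposition 7.2 (Local limit theorem for the energy).** *We have $\sup_x\sigma\nu_O([x,x+1])\le C$. Moreover, $\sigma\nu_O$ converges vaguely to $c_O$ times the Lebesgue measure.*

*Proof.* **Step 1. Adding a particle.** Let $F\in C_c^1(\mathbb R)$ be real, with $\|F\|_\infty+\|F'\|_\infty\le C$. Then
$$
|F(x)e^{-x/2}-F(y)e^{-y/2}|\lesssim|e^{-x/2}-e^{-y/2}| .
$$
Taking matrix elements between eigenvectors of $A^+$ and $A'$, we see that (7.1) remains true with $F(x)e^{-x/2}$ in place of $e^{-x/2}$. Using both versions,
$$
\operatorname{Tr}\big[P_I\iota F(A^+)e^{-A^+/2}Oe^{-A^+/2}\iota^*P_I\big]=\operatorname{Tr}\big[F(A')e^{-A'}P_I\iota O\iota^*P_I\big]+O(T^{-5/2}\mathsf Z).
$$

Multiply by $N+1$. We have $(N+1)\iota^*P_I\iota=\sum_{\mathcal R_I}n_j$. Also $a(u_j)Oa^*(u_j)=O(1+n_j)$, because $u_j\perp\varphi$. Thus
$$
\sum_{j\in\mathcal R_I}\operatorname{Tr}\big[n_jF(A^+)e^{-A^+/2}Oe^{-A^+/2}\big]=\sum_{j\in\mathcal R_I}e^{-\beta\varepsilon_j}\operatorname{Tr}\big[F(A+\beta\varepsilon_j)e^{-A}O(1+n_j)\big]+O(T^{1/2}\mathsf Z).
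$$

We now replace $n_j$ by $\gamma_j$ on both sides. Let $\mathsf p(F)$ be the sum of the Gibbs probabilities that $A$, respectively $A^+$, lies within distance $3$ of $\operatorname{supp}F$. On the left the error is at most
$$
\|e^{-A^+/2}Y_1\|_2\,\|F(A^+)e^{-A^+/2}\|_2\lesssim\mathsf Z\sqrt{N\mathsf p(F)} .
$$
On the right the same bound holds after writing
$$
F(A+\beta\varepsilon_j)=F(A+2)+\int_2^3F'(A+y)\,\mathbf 1(y<\beta\varepsilon_j)\,dy .
$$

Note that $e^{-\beta\varepsilon_j}(1+\gamma_j)=\gamma_j$. Let $\pi_I$ be the probability measure proportional to $\sum_{\mathcal R_I}\gamma_j\delta_{\beta\varepsilon_j}$. Dividing by $\mathsf Z\sum_{\mathcal R_I}\gamma_j\asymp\mathsf ZN$, we get
$$
\iint F(x+y)\,\pi_I(dy)\,\nu_O(dx)=\mathsf Z^{-1}\operatorname{Tr}\big[OF(A^+)e^{-A^+}\big]+O\Big(T^{-5/2}+T^{-3/2}\sqrt{\mathsf p(F)}\Big). \tag{7.2}
$$
The main term on the right does not depend on $I$.

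**Step 2. Comparing two reservoirs.** Fix $0<\delta\le1/3$. Subtract (7.2) for $I=[2,2+\delta]$ from (7.2) for $I=[2+2\delta,2+3\delta]$. The difference of the two distribution functions is non-negative, is supported in $[2,2+3\delta]$, and has integral at least $\delta$. Let $\phi$ be this difference, normalized as a probability density. Then
$$
\sigma\Big|\iint F'(x+y)\phi(y)\,dy\,\nu_O(dx)\Big|\le C_\delta\Big(T^{-1}+\sqrt{\mathsf p(F)}\Big).
$$
For $\psi\in C_c(\mathbb R)$ define
$$
q(x_0)=\sigma\iint\psi(x+y-2-x_0)\,\phi(y)\,dy\,\nu_O(dx).
$$
Choosing $F'=\psi(\cdot-2-x_0)-\psi(\cdot-2-x_1)$ gives
$$
|q(x_0)-q(x_1)|\le C_{\delta,\psi}\Big(T^{-1}+\sqrt{\mathsf p(F)}\Big). \tag{7.3}
$$

Letting $x_1\to\infty$ shows that $q$ is uniformly bounded. With $\delta=1/3$ and a suitable $\psi\ge0$, this is the first assertion.

Next take $x_0=0$ and $|x_1|\le\epsilon\sigma$. The central limit theorems for $A$ and $A^+$ give $\mathsf p(F)\le C\epsilon+o(1)$. Average (7.3) over $x_1$ and use (6.4). Letting $N\to\infty$ and then $\epsilon\to0$, we find $q(0)\to c_O\int\psi$.

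Finally let $\delta\to0$. By the first assertion and the uniform continuity of $\psi$, we conclude that $\sigma\int\psi\,d\nu_O\to c_O\int\psi$. ∎

Set $\Omega=Z_Ne^{\beta E}/\sigma$. Integrating $e^y$ against $\nu_O(dy)$ over $(-\infty,x]$, we obtain
$$
\operatorname{Tr}\big[O\,\mathbf 1(H_N\le E+xT)\big]=\Omega\,\big(c_Oe^x+o(1)\big), \tag{7.4}
$$
locally uniformly in $x$. This already proves Theorem 2.4 when $\Delta\gtrsim T$.

### 7.3. Narrow windows and conclusion

*Proof of Theorem 2.4.* Let $\mathsf a=(x^1+\partial_1)/\sqrt2$ and $\mathsf b=N^{-1/2}d\Gamma(\mathsf a)$. The interaction is translation invariant, so the first coordinate of the center of mass separates:
$$
\mathfrak h^N\simeq\ell^2(\mathbb N)\otimes\mathfrak h'',\qquad H_N=\mathsf b^*\mathsf b+H''.
$$
Put $\Omega_O(E')=\operatorname{Tr}[O\,\mathbf 1(E'-1<H_N\le E')]$.

**Step 1. Counting.** The number $\Omega_1(E')$ equals the number of eigenvalues of $H''$ that are at most $E'$. It is therefore non-decreasing in $E'$, and (7.4) implies, locally uniformly in $x$,
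$$
\Omega_1(E+xT)=\beta\Omega\,\big(c_1e^x+o(1)\big),\qquad c_1=(2\pi)^{-1/2}. \tag{7.5}
$$

**Step 2. Slow variation of $\Omega_O$.** Let $E_1=E+O(T)$ and fix a small $\delta>0$. For an eigenvector $\Phi$ of $H''$ with eigenvalue $E''$, set
$$
l_\Phi=\lfloor E_1-E''\rfloor,\qquad\Psi_{l,\Phi}=|l\rangle\otimes\Phi,\qquad O(l,\Phi)=\langle\Psi_{l,\Phi},O\Psi_{l,\Phi}\rangle .
$$
For integers $0\le j\le\delta T$,
$$
\Omega_O(E_1+j)=\sum_{\Phi:\,E''\le E_1+j}O(l_\Phi+j,\Phi).
$$
By (7.5), the vectors with $|E''-E_1|\le\delta T$ contribute at most $(C\delta+o(1))\beta\Omega$. For the others $l_\Phi+1\ge\delta T$, and we use
$$
O(l+1,\Phi)-O(l,\Phi)=(l+1)^{-1/2}\,\langle\Psi_{l+1,\Phi},[O,\mathsf b^*]\Psi_{l,\Phi}\rangle .
$$

The functions $\mathsf a\varphi$ and $\mathsf a^*\varphi$ are odd, hence orthogonal to $\varphi$. The part of $d\Gamma(\mathsf a^*)$ that does not commute with $\mathcal N_0$ is $a^*(\mathsf a^*\varphi)a(\varphi)+a^*(\varphi)a(\mathsf a\varphi)$. It changes $\mathcal N_0$ by one, and so it changes $O$ by at most $CN^{-1/2}$. Therefore
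$$
\|[O,\mathsf b^*]\Psi\|^2\lesssim N^{-1}\langle\Psi,(1+\mathcal N_1)\Psi\rangle,\qquad\mathcal N_1=d\Gamma\big(|\mathsf a\varphi\rangle\langle\mathsf a\varphi|+|\mathsf a^*\varphi\rangle\langle\mathsf a^*\varphi|\big).
$$

Let $\Gamma'$ be the uniform state on the window $(E_1-1,E_1+\delta T]$. By (7.4), its rank is of order $\Omega$, and $\mathcal H(\Gamma',\Gamma_N)\le\log\sigma+C_\delta$. Since $\|\tilde\gamma\|\lesssim T$, we have $\operatorname{Tr}\tilde\Gamma^0e^{c\beta\mathcal N_1}\le C$. Then (2.5) and (5.1) give $\operatorname{Tr}\Gamma'\mathcal N_1\lesssim T\log N$.

Each eigenvector in the window occurs at most once in the telescoping sums. By the Cauchy–Schwarz inequality, their total is at most
$$
C(\delta T)^{-1/2}\,\Omega\,(T\log N/N)^{1/2}=o(\beta\Omega).
$$
Hence $|\Omega_O(E_1+j)-\Omega_O(E_1)|\le(C\delta+o(1))\beta\Omega$.

**Step 3. Conclusion.** Average over $1\le j\le\delta T$, evaluate the average by (7.4), and let $\delta\to0$. This gives
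$$
\Omega_O(E+xT)=\beta\Omega\,\big(c_Oe^x+o(1)\big),
$$
locally uniformly in $x$. Now sum over the $\Delta$ unit windows. By (7.4), those below $E-LT$ contribute at most $(Ce^{-L}+o(1))\Omega$. We obtain
$$
\operatorname{Tr}O\Pi_N=(1-e^{-\beta\Delta})\,\Omega\,\big(c_O+o(1)\big).
$$
For $O=1$ this is (2.3), by (2.2). For general $O$ it shows that the microcanonical expectation of $O$ tends to $c_O/c_1=\mathbb E[o_*(\mathsf Y)\mid\mathsf X=0]$. This is the stated limit law. ∎

## Appendix A. Bounds on collisions

We write $\preceq$ for the pointwise order of integral kernels. By the Feynman–Kac formula, deleting interaction terms increases the kernel of $e^{-sH_n}$. The first lemma is a canonical version of Ginibre's bounds [Gi]. Put
$$
\bar\varrho(x)=T^{3/2}+Ne^{-c|x|^2}.
$$

**Lemma A.1 (Pointwise bounds on density matrices).** *For $q\le3$ and $N-2\le n\le N$,*
$$
0\le\operatorname{Tr}_{\mathfrak h^n}\big[a^*_{y_1}\cdots a^*_{y_q}a_{x_q}\cdots a_{x_1}e^{-\beta H_n}\big]\lesssim Z_N\prod_{i\le q}\sqrt{\bar\varrho(x_i)\bar\varrho(y_i)} .
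$$

*Proof.* Let $S_n(f_1,\dots,f_q;f'_1,\dots,f'_q)$ be this trace, tested against non-negative functions or point masses. It is symmetric under the exchange of the two lists. We have
$$
a(f)e^{-\beta H_n}\preceq e^{-\beta H_{n-1}}a(e^{-\beta h}f).
$$
Cyclicity of the trace and the commutation relations then give
$$
S_n(f_1,f_2,\dots;f')\le S_{n-1}(e^{-\beta h}f_1,f_2,\dots;f')+\sum_i\langle f_i',e^{-\beta h}f_1\rangle\,S_{n-1}(f_2,\dots;(f'_j)_{j\ne i}).
$$

Apply this $\lceil T\rceil$ times to each argument in turn. Each contracted pair produces a factor at most $\sum_{j\ge1}\sup_{x,y}e^{-j\beta h}(x,y)\lesssim T^{3/2}$. Each uncontracted point mass $\delta_x$ becomes $e^{-\lceil T\rceil\beta h}\delta_x$, whose $L^2$ norm is $O(e^{-c|x|^2})$.

The remaining trace is bounded using $\|a(f)\|\le\sqrt N\|f\|_2$. It involves a partition function $Z_{n'}$ with $N-7T\le n'\le N$, and $Z_{n'}\lesssim Z_N$ by (6.1). ∎

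**Lemma A.2 (Collisions outside the condensate).** *Let $\mathbf 1_{\rm out}=\mathbf 1(|x_1|>T^{1/4})$ and $s=\beta/2$. Then*
$$
\big\|\mathbf 1_{\rm out}\big(e^{-s(h_1+H_N)}-e^{-sH_{N+1}}\big)\iota\big\|_2^2\lesssim T^{-5}Z_N .
$$

*Proof.* **Step 1. Reduction to three particles.** We regard the semigroups as acting on non-symmetric functions. Let
$$
d_{12}=e^{-s(h_1+h_2)}-e^{-s(h_1+h_2+V_N)}\succeq0 .
$$
We use $1-\prod_je^{-v_j}\le\sum_j(1-e^{-v_j})$ in the Feynman–Kac formula. The difference of semigroups in the statement is then non-negative and is dominated by $\sum_{j\ge2}d_{1j}\otimes e^{-sH_{N-1}}$, where $H_{N-1}$ acts on the particles other than $1$ and $j$.

Expanding the square and deleting further interactions, the squared norm is at most
$$
\sum_{q=2,3}N^{q-1}\operatorname{Tr}\big[\iota\iota^*\,K_q\otimes e^{-\beta H_{N+1-q}}\big],
$$
where $\iota\iota^*$ is the symmetrizer and
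$$
K_2=d_{12}\mathbf 1_{\rm out}d_{12},\qquad K_3=(d_{13}e^{-sh_2})\,\mathbf 1_{\rm out}\,(d_{12}e^{-sh_3}).
$$
Each trace equals
$$
\frac{(N+1-q)!}{(N+1)!}\int K_q(y;x)\,\operatorname{Tr}\big[a_{x_1}\cdots a_{x_q}a^*_{y_q}\cdots a^*_{y_1}e^{-\beta H_{N+1-q}}\big]\,dx\,dy .
$$
We normal order and apply Lemma A.1. It then suffices to prove, for each permutation $\pi$,
$$
\int K_q(y;x)\prod_{i\le q}\Big(\delta(x_i-y_{\pi(i)})+\sqrt{\bar\varrho(x_i)\bar\varrho(y_{\pi(i)})}\Big)\,dx\,dy\lesssim T^{-2}. \tag{A.1}
$$

**Step 2. The collision kernel.** A Brownian motion started at $x$ hits the ball of radius $R/N$ before time $s$ with probability at most $C(N|x|)^{-1}e^{-cT|x|^2}$. A bridge of duration $s$ that hits this ball does so in its first or in its second half. By the strong Markov property and time reversal, the total mass of such bridges from $x$ to $y$ is at most
$$
CN^{-1}\big(|x|^{-1}+|y|^{-1}\big)\,T^{3/2}e^{-cT(|x|^2+|y|^2)} .
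$$

Apply this to the relative coordinate in $d_{12}$, and use Mehler's formula for the center of mass. Put $\varpi(x)=1+(\sqrt T|x|)^{-1}$. For a finite set of points that includes $x_1$, put $\mathfrak E=\exp(-cT\operatorname{diam}^2-c\beta|x_1|^2)$. We obtain
$$
d_{12}(y;x)\lesssim T^{1/2}\big(\varpi(x_1-x_2)+\varpi(y_1-y_2)\big)\,\mathfrak E .
$$
Since $\varpi^2$ is locally integrable, it follows, with a smaller $c$, that
$$
K_q(y;x)\lesssim T^{3q/2-5}\,\varpi(x_1-x_2)\,\varpi(y_1-y_q)\,\mathfrak E .
$$

Because of $\mathbf 1_{\rm out}$, there is an additional factor $O(T^{-\infty})$ unless all the points have modulus at least $T^{1/4}/2$. We may therefore replace $\bar\varrho$ by $CT^{3/2}$ in (A.1).

Consider a term of (A.1) with $q'$ such factors and $q-q'$ delta functions. It has $q+q'$ independent points. The integral over $x_1$ gives $T^{3/2}$, and each of the other integrals gives $T^{-3/2}$. The term is thus bounded by
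$$
CT^{3q/2-5}\;T^{3q'/2}\;T^{3/2}\;T^{-3(q+q'-1)/2}=CT^{-2}.
$$
This proves (A.1). ∎
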